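\documentclass{amsart}

\usepackage{amssymb}

\title[Spherical maximal functions with arbitrary radii]
  {Endpoint estimates for spherical maximal functions
  with arbitrary sets of radii}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\Pt}{\widetilde{P}}
\newcommand{\pt}{{\widetilde{p}}}
\newcommand{\qt}{{\widetilde{q}}}
\newcommand{\dd}{\,\mathrm{d}}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
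\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\maketitle

\section{Introduction}

Let $d \ge 2$, $\sigma = (d-1)/2$,
and let $E$ be a nonempty subset of $[1,2]$.

For a continuous function $f$ with compact support in $\R^d$,
let $A_t f(x)$ be the mean value of $f$
on the sphere with center $x$ and radius $t$, and set
\begin{equation*}
  M_E f(x) = \sup_{t \in E} \abs{A_t f(x)}.
\end{equation*}
We write $\norm{M_E}_{p \to q}$ for the least constant,
possibly infinite, in the estimate
\begin{equation} \label{eq:main}
  \norm{M_E f}_{q} \le C \norm{f}_{p}.
\end{equation}
By translation invariance it can be finite only if $p \le q$.
The size of $E$ is measured by the least number $N(E,\delta)$
of intervals of length $\delta$ which cover it.
Constants implicit in $\les$ and $\approx$ may depend on $d$
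and on the exponents, but never on $E$.

\begin{definition}
  As in~\cite{AHRS}, for $0 < \beta, \gamma \le 1$
  we consider the following points in the $(1/p,1/q)$ plane:
  \begin{align*}
    Q_1 &= (0,0), &
    Q_{2,\beta} &= \Bigl(\frac{d-1}{d-1+\beta}, \frac{d-1}{d-1+\beta}\Bigr), \\
    Q_{3,\beta} &= \Bigl(\frac{d-\beta}{d-\beta+1}, \frac1{d-\beta+1}\Bigr), &
    Q_{4,\gamma} &= \Bigl(\frac{d(d-1)}{d^2+2\gamma-1},
      \frac{d-1}{d^2+2\gamma-1}\Bigr).
  \end{align*}
  The set $E$ has \emph{bounded $\beta$-Minkowski characteristic}
  if $\delta^\beta N(E,\delta)$ is bounded for $0 < \delta \le 1$.
  It has \emph{bounded $\gamma$-Assouad characteristic}
  if $(\delta/|J|)^\gamma N(E \cap J,\delta)$ is bounded
  for intervals $J \subset [1,2]$ and $0 < \delta \le |J|$.
\end{definition}

For the full interval, the theorems of Stein~\cite{Ste1976}
and Bourgain~\cite{Bou1986} on the diagonal $p=q$
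were extended by Schlag~\cite{Sch1997},
Schlag and Sogge~\cite{SchSog1997} and Lee~\cite{Lee2003}:

\begin{theorem} \label{thm:lee}
  If $E = [1,2]$, then~\eqref{eq:main} holds on the closed convex hull
  of $Q_1$, $Q_{2,1}$, $Q_{3,1}$, $Q_{4,1}$,
  except possibly at $Q_{4,1}$
  and on the closed segment $[Q_{2,1},Q_{3,1}]$.
\end{theorem}

On the excluded segment the estimate is false.
The vertex $Q_{4,1}$ was settled, affirmatively,
in a recent paper of Lee and Zhao~\cite{LeeZha2026}.

Less is known for general sets of radii.
Seeger, Wainger and Wright~\cite{SWW1995} found
the critical exponent on the diagonal.
For $p<q$, Anderson, Hughes, Roos and Seeger~\cite{AHRS}
proved \emph{restricted weak type} estimates
at $Q_{2,\beta}$ and $Q_{3,\beta}$, $\beta<1$,
for sets with bounded $\beta$-Minkowski characteristic.
They did the same at $Q_{4,\gamma}$
for sets with bounded $\gamma$-Assouad characteristic,
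leaving out the case $d=2$, $\gamma \ge 1/2$,
which is due to Lee, Roncal, Zhang and Zhao~\cite{LRZZ}.
These results give~\eqref{eq:main} on open edges by interpolation,
but not at the vertices.
Moreover, Roos and Seeger~\cite{RooSee2023} showed that the region
where~\eqref{eq:main} holds need not be a polygon.
It can have a whole arc of extreme points,
none of which is accessible by interpolation.
The problem of finding this region for every $E$
is raised in the survey~\cite{RooSee2025},
which then concentrates on its closure.
For radial functions and $d \ge 3$
the problem is solved in~\cite{BRS, Zha2024}.

We solve it for $p<q$ in all dimensions $d \ge 3$,
and in the plane outside one triangle of exponents,
by computing the order of magnitude of $\norm{M_E}_{p\to q}$.

\begin{definition} \label{def:K}
  Let $1<p<q<\infty$. The quantity $K_{p,q}(E)$ is defined as follows:
  \begin{itemize}
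  \item if $q>p'$,
    \begin{equation} \label{eq:K1}
      K_{p,q}(E) =
      \sup_{\substack{J \subset [1,2] \\ 0<\delta\le |J|}}
      N(E \cap J,\delta)^{\frac1q}
      \Bigl(\frac\delta{|J|}\Bigr)^{\sigma(\frac1{p'}-\frac1q)}
      \delta^{\frac dq-\frac1p},
    \end{equation}
    where $J$ ranges over intervals;
  \item if $q \le p'$ and $p \ne d/(d-1)$,
    \begin{equation} \label{eq:K2}
      K_{p,q}(E) = \sup_{0<\delta\le1}
      \bigl(\delta N(E,\delta)\bigr)^{\frac1q} \delta^{d-1-\frac dp};
    \end{equation}
  \item if $q \le p'$ and $p = d/(d-1)$,
    \begin{equation} \label{eq:K3}
      K_{p,q}(E) = \sup_{0<\delta\le1}
      \bigl(\delta N(E,\delta)\bigr)^{\frac1q}
      \Bigl(\log\frac2\delta\Bigr)^{\frac1d}.
    \end{equation}
  \end{itemize}
\end{definition}

\begin{theorem}[Global estimates] \label{thm:global}
  Let $d \ge 2$ and $1<p<q<\infty$.
  If $d=2$, exclude the exponents which satisfy all three conditions
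  \begin{equation} \label{eq:triangle}
    p>2, \qquad q \le \frac{5p}3, \qquad \frac3p-\frac1q>1.
  \end{equation}
  Then, for every nonempty $E \subset [1,2]$,
  \begin{equation*}
    \norm{M_E}_{p\to q} \approx K_{p,q}(E).
  \end{equation*}
  In particular, \eqref{eq:main} holds if and only if $K_{p,q}(E)<\infty$.
\end{theorem}

Evaluating $K_{p,q}(E)$ at the two vertices,
neither of which satisfies~\eqref{eq:triangle},
we obtain the strong form of the endpoint estimates of~\cite{AHRS, LRZZ}.

\begin{corollary} \label{cor:vertices}
  Let $d \ge 2$, $0<\beta<1$ and $0<\gamma\le1$.
  The estimate~\eqref{eq:main} holds at $Q_{3,\beta}$
  if and only if $E$ has bounded $\beta$-Minkowski characteristic.
  It holds at $Q_{4,\gamma}$
  if and only if $E$ has bounded $\gamma$-Assouad characteristic.
\end{corollary}

\begin{remark}
  The case $\gamma=1$ is the theorem of Lee and Zhao.
  The other cases of corollary~\ref{cor:vertices} are,
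  to our knowledge, new, even for the middle third Cantor set.
  Note the contrast between $Q_{3,\beta}$ with $\beta<1$
  and $Q_{3,1}$, where the estimate fails for the full interval.
\end{remark}

\begin{remark}
  The lower bound in theorem~\ref{thm:global} comes from known examples,
  which we recall in section~\ref{sec:examples}.
  The upper bound for $q<p'$ and $p \ne d/(d-1)$
  is essentially contained in~\cite{AHRS}.
  Our contribution is the upper bound for $q \ge p'$
  and for $p=d/(d-1)$.
\end{remark}

\begin{remark}
  With $p=q$, the expressions~\eqref{eq:K2} and~\eqref{eq:K3}
  are those in the endpoint problems
  which originate in~\cite{SWW1995, SWW1997};
  see~\cite[section 3]{RooSee2025}.
  Theorem~\ref{thm:global} contains their off-diagonal versions.
  It says nothing about the diagonal itself.
\end{remark}

The difficulty is that, at a boundary point,
all dyadic frequencies may contribute equally.
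We deal with it by the method which Foschi~\cite{Fos2005},
building on Keel and Tao~\cite{KeeTao1998},
used for inhomogeneous Strichartz estimates.
He interpolates the dispersive inequality with the $TT^*$ estimates
to get bounds at a single scale for an open set of exponents.
He then cuts the functions according to their size in time,
and makes the sum over scales converge
by perturbing the exponents of the two factors separately.
We apply this to the product of two different frequencies.
The use of such a product in an endpoint maximal problem
is taken from An, Li and Wang~\cite{ALW2026},
who treat the wave propagator over all times.
An arbitrary set $E$ has no self-similarity
which would relate the two frequencies,
and lemmas~\ref{lem:lifespan} and~\ref{lem:cone} take its place.

To state the estimates at a single scale,
fix $\chi \in C_c^\infty((1/2,2))$
with $\sum_{j\in\Z} \chi(2^{-j}r)=1$ for $r>0$.
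For $j \ge 1$ let $P_j = \chi(2^{-j}|D|)$
and $U_j(t) = e^{\pm it|D|}P_j$, with either choice of sign.
Let $P_0 = 1-\sum_{j\ge1}P_j$.
We call a set $\mT \subset [1,2]$
\emph{$\alpha$-thin at scale $2^{-j}$}
if it is $2^{-j}$-separated and
\begin{equation*}
  \#(\mT \cap J) \le 2 (2^j|J|)^\alpha
  \qquad \text{for all intervals $J$ with $|J| \ge 2^{-j}$}.
\end{equation*}

\begin{theorem}[Local estimates] \label{thm:local}
  Let $1<p<\infty$, $p'<q<\infty$ and $\alpha=\sigma(q/p'-1)$.
  Assume either that $p \le 2$,
  or that $d=2$, $2<p\le5/2$ and $5p/3<q\le2p$.
  For small $\eps_0>0$ define $a_\pm, b_\pm \in (1,\infty)$
  by $1/b_\pm = 1/q \pm \eps_0$ and by the relation
  \begin{equation} \label{eq:plane}
    \frac\alpha a+\frac\sigma b = \frac\sigma{p'}.
  \end{equation}
  If $\eps_0$ is small enough, then
  \begin{equation} \label{eq:local}
    \Bigl(\sum_{t\in\mT}\norm{U_j(t)f}_b^a\Bigr)^{1/a}
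    \les 2^{j(\sigma+\frac1p-\frac db)} \norm{f}_p
  \end{equation}
  for $(a,b)=(a_\pm,b_\pm)$, for all $j\ge1$
  and all sets $\mT$ which are $\alpha$-thin at scale $2^{-j}$.
\end{theorem}

\begin{remark}
  Estimates of this kind with $a=b$ appear
  in~\cite{AHRS, RooSee2023, LRZZ}.
  We need to move away from $a=b$ in both directions.
\end{remark}

\section{Proof of the local estimates}

Plancherel's theorem and stationary phase give
the energy and dispersive bounds
\begin{align}
  \label{eq:energy}
  \norm{U_j(t)}_{2\to2} &\les 1, \\
  \label{eq:disp}
  \norm{U_j(t)U_j(s)^*}_{1\to\infty} + \norm{U_j(t-s)}_{1\to\infty}
  &\les 2^{jd}(1+2^j|t-s|)^{-\sigma}.
\end{align}
When $d=2$ and $p>2$, and only then, we also use the following
consequence of the bilinear estimate for the cone.

\begin{proposition}[{\cite[proposition 2.1]{LRZZ}, case $d=2$}]
  \label{pro:LRZZ}
  Let $d=2$, $1/3<\alpha\le1$, $\qt>(8+6\alpha)/3$
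  and $1-1/\pt=(1+2\alpha)/\qt$.
  If $\mT$ is $\alpha$-thin at scale $2^{-j}$, then
  \begin{equation*}
    \Bigl(\sum_{t\in\mT}\norm{U_j(t)f}_\qt^\qt\Bigr)^{1/\qt}
    \les 2^{j(\frac12+\frac1\pt-\frac2\qt)} \norm{f}_\pt.
  \end{equation*}
\end{proposition}

\begin{proof}[Proof of theorem~\ref{thm:local}]
  Keep $\alpha$ fixed and let $p$ vary.
  Let $\mE$ be the set of points $(1/p,1/a,1/b)$
  of the plane~\eqref{eq:plane}
  at which~\eqref{eq:local} holds uniformly in $j$ and $\mT$.
  The power of $2^j$ in~\eqref{eq:local}
  is an affine function of the point,
  so $\mE$ is convex by complex interpolation~\cite{BerLof1976}.
  Since $t \ge 1$ on $\mT$ and $d-\sigma=\sigma+1$,
  the bound~\eqref{eq:disp} shows that $(1,0,0) \in \mE$.

  Next let $p=2$ and $2<a,b<\infty$,
  so that $\sigma(1-2/b)=2\alpha/a$.
  List the points of $\mT$ as $t_1<t_2<\cdots$.
  Thinness gives $1+|m-n| \le 2(2^j|t_m-t_n|)^\alpha$ for $m \ne n$.
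  Hence, interpolating~\eqref{eq:energy} and~\eqref{eq:disp},
  \begin{equation*}
    \norm{U_j(t_m)U_j(t_n)^*}_{b'\to b}
    \les 2^{jd(1-\frac2b)} (1+|m-n|)^{-\frac2a}.
  \end{equation*}
  Convolution with $(1+|n|)^{-2/a}$ maps $\ell^{a'}(\Z)$ to $\ell^a(\Z)$,
  by the Hardy--Littlewood--Sobolev inequality.
  The $TT^*$ argument then gives~\eqref{eq:local}
  with the constant $2^{jd(1/2-1/b)}$, as required.

  The segments which join these points to $(1,0,0)$
  cover all points of~\eqref{eq:plane}
  with $1<p\le2$ and $p'<a,b<\infty$.
  The point $(1/p,1/q,1/q)$ in the statement satisfies~\eqref{eq:plane},
  and $q>p'$. This proves the theorem for $p\le2$.

  Finally let $d=2$, $2<p\le5/2$ and $5p/3<q\le2p$.
  From $2\alpha=q-q/p-1$ we get $1/3<\alpha\le1$ and $q>(8+6\alpha)/3$.
  By proposition~\ref{pro:LRZZ}, $\mE$ contains the point
  $(1/\pt,1/\qt,1/\qt)$ with $\qt$ slightly smaller than $q$,
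  and then $\pt>p$.
  It also contains a segment in $p=2$
  around the point with $a=b=2+4\alpha$.
  The triangle spanned by that point and this segment
  has $(1/p,1/q,1/q)$ in its interior,
  relative to the plane~\eqref{eq:plane}.
\end{proof}

We shall need thin measures as well as thin sets.
Let $\mD_j$ be the partition of $[1,2]$
into dyadic intervals of length $2^{-j}$, the last one closed,
and let $t_I$ be the left endpoint of $I$.

\begin{proposition} \label{pro:weighted}
  In the setting of theorem~\ref{thm:local},
  let $m:\mD_j\to[0,\infty)$ satisfy
  \begin{equation} \label{eq:thinmeasure}
    \sum_{I:\,t_I\in J} m(I) \le (2^j|J|)^\alpha
    \qquad \text{for all intervals $J$ with $|J|\ge2^{-j}$}.
  \end{equation}
  Then, for $(a,b)=(a_\pm,b_\pm)$,
  \begin{equation*}
    \Bigl(\sum_{I\in\mD_j} m(I)\norm{U_j(t_I)f}_b^a\Bigr)^{1/a}
    \les 2^{j(\sigma+\frac1p-\frac db)} \norm{f}_p.
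  \end{equation*}
\end{proposition}

\begin{proof}
  We use the systematic sampling of statisticians.
  Note that $m(I) \le 1$.
  Place on the real line consecutive half open intervals $S_I$
  of lengths $m(I)$, in the same order as the intervals $I$.
  For $0\le\theta<1$ let $\mT_\theta$ be the set of those $t_I$
  for which $S_I$ meets $\theta+\Z$. Then
  \begin{equation*}
    \#(\mT_\theta\cap J) \le 1+\sum_{I:\,t_I\in J}m(I),
  \end{equation*}
  so $\mT_\theta$ is $\alpha$-thin.
  The set of $\theta$ for which $t_I\in\mT_\theta$ has measure $m(I)$.
  Apply~\eqref{eq:local} to $\mT_\theta$,
  raise to the power $a$ and integrate in $\theta$.
\end{proof}

\section{Dyadic decompositions of radii and frequencies}
\label{sec:dyadic}

The quantity $K_{p,q}(E)$ increases with $E$, and it is always $\ges 1$.
By continuity in $t$ and monotone convergence,
it suffices to prove the upper bound for finite sets $E$.
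For such a set we fix a measurable function $t:\R^d\to E$
and estimate, uniformly in this function, the linear operators
\begin{equation*}
  Tf(x) = A_{t(x)}f(x), \qquad
  T_jf(x) = A_{t(x)}P_jf(x), \qquad
  T = \sum_{j\ge0}T_j.
\end{equation*}
We have $|T_0f| \les (1+|\cdot|)^{-d-1}*|f|$,
so $T_0$ maps $L^r$ to $L^s$ whenever $1\le r\le s\le\infty$.

Let $\mD_j(E)$ be the set of intervals in $\mD_j$ which meet $E$.
Its cardinality is comparable to $N(E,2^{-j})$.
For $j\ge1$ and $I\in\mD_j$ put
\begin{equation*}
  v_jf(\cdot,I) = \sum_\pm \psi_j*\bigl|e^{\pm it_I|D|}P_jf\bigr|,
  \qquad \psi_j(x) = 2^{jd}(1+2^j|x|)^{-d-1}.
\end{equation*}
This function is constant up to a bounded factor
on every cube of side $2^{-j}$.
By Young's inequality, it obeys the same $L^b$ bounds as $U_j(t_I)f$.
Moreover, for $t\in I$,
\begin{equation} \label{eq:majorant}
  2^{j\sigma}\abs{A_tP_jf(x)} + \bigl|e^{it|D|}P_jf(x)\bigr|
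  \les v_jf(x,I).
\end{equation}
Indeed, for $|\xi|\ge1$ the multiplier of $A_t$
is $\sum_\pm e^{\pm it|\xi|}s_\pm(t\xi)$,
where $s_\pm$ are symbols of order $-\sigma$.
Smoothly cut off to $|\xi|\approx2^j$, the multipliers
$2^{j\sigma}s_\pm(t\xi)e^{\pm i(t-t_I)|\xi|}$ and $e^{i(t-t_I)|\xi|}$
have kernels bounded by a constant times $\psi_j$.

We write $\Pt_j=P_{j-1}+P_j+P_{j+1}$, so that $P_j=P_j\Pt_j$.
Littlewood--Paley theory gives
\begin{equation} \label{eq:LP}
  \Bigl(\sum_{j\ge1}\|\Pt_jf\|_p^q\Bigr)^{1/q} \les \norm{f}_p,
  \qquad 1<p<\infty, \quad q\ge\max(p,2).
\end{equation}
Sums over scales will be handled by the following standard lemma
(compare~\cite{Ker2001}),
whose proof is recalled in appendix~\ref{sec:appendix}.

\begin{lemma} \label{lem:sum}
  Let $1\le q<\infty$ and $\eps>0$.
  If the functions $F_j\ge0$ and the numbers $c_j\ge0$ satisfy
  $\norm{F_jF_k}_{q/2}\le2^{-\eps|j-k|}c_jc_k$ for all $j$ and $k$, then
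  \begin{equation*}
    \Bigl\|\sum_jF_j\Bigr\|_q \les \Bigl(\sum_jc_j^q\Bigr)^{1/q}.
  \end{equation*}
\end{lemma}

\section{Proof of the global estimates: the case $q>p'$}

Let $p$, $q$, $\alpha$, $a_\pm$, $b_\pm$ be as in theorem~\ref{thm:local}.
We carry a further parameter $\nu$,
which equals $1/p$ for spherical means
and will take other values for the wave equation. Assume that
\begin{equation} \label{eq:eta}
  \eta = \nu-\frac\sigma{p'}>0,
\end{equation}
set $\kappa=d-q\nu$, and suppose that
\begin{equation} \label{eq:cover}
  N(E\cap J,\delta) \le K^q \Bigl(\frac{|J|}\delta\Bigr)^\alpha \delta^{-\kappa},
  \qquad J\subset[1,2], \quad 0<\delta\le|J|.
\end{equation}
Define
\begin{equation*}
  w_jf(x,I) = 2^{j(\nu-\sigma-\frac1p)}v_jf(x,I),
\end{equation*}
and let $W_jf(x)=w_jf(x,I)$,
where $I\in\mD_j$ is the interval which contains $t(x)$.

\begin{proposition} \label{pro:bilinear}
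  There exists $\eps>0$ such that, for all $j,k\ge1$,
  \begin{equation*}
    \norm{W_jf \cdot W_kg}_{q/2}
    \les K^2\, 2^{-\eps|j-k|}\norm{f}_p\norm{g}_p.
  \end{equation*}
\end{proposition}

We first compare $w_jf(\cdot,I)$ with a wave packet
of height $h$ and volume $\mu$ which keeps its shape for a time $\ell$.
The dyadic level sets of $\ell$ play the part of
the atoms in time of~\cite{Fos2005}.
The important point is that~\eqref{eq:packing} below
holds at all finer scales, and not only for $k=j$.

\begin{lemma} \label{lem:lifespan}
  Let $\norm{f}_p=1$ and $P_jf\ne0$.
  There is a function $\ell:[1,2]\to(0,\infty)$,
  constant on each interval of $\mD_j$, such that, with
  \begin{equation*}
    h = 2^{j\nu}(2^j\ell)^{-\sigma/p'}, \qquad
    \mu = 2^{-jd}(2^j\ell)^\sigma,
  \end{equation*}
  we have
  \begin{gather}
    \label{eq:molecule}
    \norm{w_jf(\cdot,I)}_b \le h(I)\mu(I)^{1/b},
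    \qquad I\in\mD_j, \quad b\in\{b_-,q,b_+\}, \\
    \label{eq:packing}
    \sum_{I'\in\mD_k(E)}\ell(I')^{-\alpha}
    \les K^q\,2^{k(\alpha+\kappa)}, \qquad k\ge j.
  \end{gather}
\end{lemma}

\begin{proof}
  Define $\ell$ on $I\in\mD_j$ by
  \begin{equation*}
    (2^j\ell(I))^{-\alpha} = \max_\pm
    \Bigl(2^{-j(\nu-d/b_\pm)}\norm{w_jf(\cdot,I)}_{b_\pm}\Bigr)^{a_\pm}.
  \end{equation*}
  By~\eqref{eq:plane} we have
  $h\mu^{1/b_\pm}=2^{j(\nu-d/b_\pm)}(2^j\ell)^{-\alpha/a_\pm}$.
  This gives~\eqref{eq:molecule} for $b=b_\pm$,
  and H\"older's inequality gives it for $b=q$.
  Proposition~\ref{pro:weighted} implies
  \begin{equation} \label{eq:tested}
    \sum_{I\in\mD_j}m(I)(2^j\ell(I))^{-\alpha} \les 1
  \end{equation}
  for every $m$ which satisfies~\eqref{eq:thinmeasure}.

  Now let $k\ge j$ and let $J$ be an interval with $|J|\ge2^{-j}$.
  The intervals $I\in\mD_j$ with $t_I\in J$
  lie in an interval of length at most $2|J|$.
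  By~\eqref{eq:cover}, together they contain
  $\les K^q(2^k|J|)^\alpha2^{k\kappa}$ elements of $\mD_k(E)$.
  Hence, for a small constant $c>0$, the function
  \begin{equation*}
    m(I) = cK^{-q}\,2^{j\alpha-k(\alpha+\kappa)}\,
    \#\{I'\in\mD_k(E): I'\subset I\}
  \end{equation*}
  satisfies~\eqref{eq:thinmeasure}.
  For this choice, \eqref{eq:tested} is~\eqref{eq:packing}.
\end{proof}

\begin{proof}[Proof of proposition~\ref{pro:bilinear}]
  We may assume that $j\le k$, that $\norm{f}_p=\norm{g}_p=1$,
  and that $P_jf$ and $P_kg$ are not zero.
  Let $\ell_j,h_j,\mu_j$ be given by lemma~\ref{lem:lifespan} for $f$,
  and $\ell_k,h_k,\mu_k$ for $g$.
  We regard them also as functions of $x$, by composition with $t(x)$.
  The definitions of $\alpha$, $\kappa$ and $\eta$ give
  \begin{equation} \label{eq:identities}
    h_j^q\mu_j = 2^{-j(\alpha+\kappa)}\ell_j^{-\alpha},
    \qquad
    h_j = 2^{j\eta}\ell_j^{-\sigma/p'}.
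  \end{equation}
  Therefore, by~\eqref{eq:molecule} and by~\eqref{eq:packing}
  at the scale $2^{-j}$, for $b\in\{b_-,q,b_+\}$ we have
  \begin{equation} \label{eq:weightedL}
    \bigl\|h_j^{q/b-1}W_jf\bigr\|_b^b
    \le \sum_{I\in\mD_j(E)}h_j(I)^q\mu_j(I) \les K^q.
  \end{equation}
  The same holds for $k$ and $g$.

  Let $\Lambda=2^{(k-j)\eta p'/(2\sigma)}$ and
  $X=\{x:\ell_k(x)\le\Lambda\ell_j(x)\}$.
  On $X$ the two heights are far apart:
  by~\eqref{eq:identities}, $h_j/h_k\le2^{-(k-j)\eta/2}$.
  Since $q/b_\pm-1=\pm q\eps_0$, we can write
  \begin{equation*}
    W_jf\cdot W_kg =
    \Bigl(\frac{h_j}{h_k}\Bigr)^{q\eps_0}
    \bigl(h_j^{q/b_--1}W_jf\bigr)\bigl(h_k^{q/b_+-1}W_kg\bigr).
  \end{equation*}
  H\"older's inequality with $1/b_-+1/b_+=2/q$
  and~\eqref{eq:weightedL} yield
  \begin{equation*}
    \norm{W_jf\cdot W_kg}_{L^{q/2}(X)} \les K^2\,2^{-(k-j)\eta q\eps_0/2}.
  \end{equation*}

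  Outside $X$, the radius $t(x)$ lies in an interval $I'\in\mD_k(E)$
  on which $\ell_k>\Lambda\ell_j$.
  We use~\eqref{eq:molecule} and~\eqref{eq:identities} for $g$,
  and then~\eqref{eq:packing} for $f$ at the scale $2^{-k}$:
  \begin{align*}
    \int_{\R^d\setminus X}(W_kg)^q\dd x
    &\le 2^{-k(\alpha+\kappa)}
    \sum_{\substack{I'\in\mD_k(E)\\ \ell_k(I')>\Lambda\ell_j(I')}}
    \ell_k(I')^{-\alpha} \\
    &\le \Lambda^{-\alpha}2^{-k(\alpha+\kappa)}
    \sum_{I'\in\mD_k(E)}\ell_j(I')^{-\alpha}
    \les \Lambda^{-\alpha}K^q.
  \end{align*}
  As $\norm{W_jf}_q\les K$ by~\eqref{eq:weightedL},
  the product has norm $\les K^2\Lambda^{-\alpha/q}$
  in $L^{q/2}(\R^d\setminus X)$.
  Both bounds decay exponentially in $k-j$,
  because $\eta>0$ and $\alpha>0$.
\end{proof}

We can now prove the upper bound in theorem~\ref{thm:global} for $q>p'$.
Assume that $K=K_{p,q}(E)$ is finite.
Taking $|J|=\delta$ in~\eqref{eq:K1} we see that $q\le dp$.
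If theorem~\ref{thm:lee} applies to $(p,q)$,
then $\norm{M_E}_{p\to q}\les1\les K$.
It does apply when $1/p$ is smaller than the abscissa of $Q_{4,1}$.
So we may assume that
\begin{equation*}
  p \le \frac{d^2+1}{d^2-d} < \frac{d+1}{d-1},
\end{equation*}
which gives~\eqref{eq:eta} for $\nu=1/p$.
If $d\ge3$, it also gives $p<2$.
If $d=2$, $p>2$ and theorem~\ref{thm:lee} does not apply,
then either we are at $Q_{4,1}$ or $3/p-1/q>1$.
In both cases $q>5p/3$, since~\eqref{eq:triangle} is excluded.
Thus the hypotheses of theorem~\ref{thm:local} are satisfied.

For $\nu=1/p$, condition~\eqref{eq:cover} is the definition of $K$,
and~\eqref{eq:majorant} gives $|T_jf|\les W_j\Pt_jf$.
Note that $q>\max(p,p')\ge2$.
By proposition~\ref{pro:bilinear}, lemma~\ref{lem:sum} and~\eqref{eq:LP},
\begin{equation*}
  \Bigl\|\sum_{j\ge1}|T_jf|\Bigr\|_q
  \les K\Bigl(\sum_{j\ge1}\|\Pt_jf\|_p^q\Bigr)^{1/q}
  \les K\norm{f}_p.
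\end{equation*}

\section{Proof of the global estimates: the case $q\le p'$}

Here $p<2$, and only the numbers
\begin{equation*}
  \omega_j = 2^{-j}\,\#\mD_j(E) \approx 2^{-j}N(E,2^{-j})
\end{equation*}
matter. They are at most $1$ and do not increase with $j$.
We write $K=K_{p,q}(E)$ and $\lambda=d/p-d+1$.
For $k\ge0$ consider the positive operator
\begin{equation*}
  C_kf(x) = \int\Bigl(1+2^k\bigl||x-y|-t(x)\bigr|\Bigr)^{-d-1}|f(y)|\dd y,
\end{equation*}
which decreases with $k$.

\begin{lemma} \label{lem:single}
  For $j\ge1$ and $k\ge0$ we have
  \begin{align}
    \label{eq:TC}
    |T_jf| &\les 2^jC_jf, \\
    \label{eq:Cs}
    \norm{C_kf}_s &\les \omega_k^{1/s}\norm{f}_1,
    & &1\le s\le\infty, \\
    \label{eq:Trs}
    \norm{T_jf}_s &\les \omega_j^{1/s}\,2^{j(\frac dr-d+1)}\norm{f}_r,
    & &1\le r\le s\le r'.
  \end{align}
\end{lemma}

\begin{proof}
  The kernel of $A_tP_j$ is $O\bigl(2^j(1+2^j||x|-t|)^{-d-1}\bigr)$,
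  which is~\eqref{eq:TC}.
  The case $s=\infty$ of~\eqref{eq:Cs} is clear.
  For $s=1$, bound the kernel of $C_k$ by a constant times
  $\sum_{I\in\mD_k(E)}(1+2^k||x-y|-t_I|)^{-d-1}$;
  each term has integral $O(2^{-k})$ in $x$.
  These two estimates give~\eqref{eq:Trs} for $r=1$.
  By~\eqref{eq:majorant} and~\eqref{eq:energy},
  $\norm{T_jf}_2^2\les2^{-2j\sigma}\,\#\mD_j(E)\norm{f}_2^2$,
  which is the case $r=s=2$.
  The rest follows by interpolation.
\end{proof}

The next lemma pairs an energy estimate for one factor
with a dispersive estimate for the other.
H\"older's inequality would give it with $\omega_j$ in place of $\omega_k$.
The gain for $k>j$ arises because the second factor lives on thin shells,
on which the first cannot concentrate.

\begin{lemma} \label{lem:cone}
  For $j\ge1$ and $k\ge0$,
  \begin{equation*}
    \norm{T_jf\cdot C_kg}_2
    \les \omega_k^{1/2}\,2^{j(1-\frac d2)}\norm{f}_2\norm{g}_1.
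  \end{equation*}
\end{lemma}

\begin{proof}
  If $k\le j$ this follows from lemma~\ref{lem:single},
  since $\omega_j\le\omega_k$. Let $k>j$.
  By Minkowski's inequality we may replace $g$
  by a unit mass at a point $y$.
  For $I'\in\mD_k$ let $I\in\mD_j$ be the interval containing it.
  By~\eqref{eq:majorant}, the square of the left hand side
  is then at most a constant times
  \begin{equation} \label{eq:shells}
    2^{-2j\sigma}\sum_{I'\in\mD_k(E)}\int v_jf(x,I)^2
    \Bigl(1+2^k\bigl||x-y|-t_{I'}\bigr|\Bigr)^{-d-1}\dd x.
  \end{equation}
  Every sphere meets a cube $R$ of side $2^{-j}$
  in a set of area $O(2^{-j(d-1)})$.
  In polar coordinates around $y$ we see that
  the weight in~\eqref{eq:shells} has integral $O(2^{j-k}|R|)$ over $R$.
  Since $v_jf(\cdot,I)$ is essentially constant on $R$,
  each integral in~\eqref{eq:shells} is
  $\les2^{j-k}\norm{v_jf(\cdot,I)}_2^2\les2^{j-k}\norm{f}_2^2$.
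  There are $2^k\omega_k$ terms, and $1-2\sigma=2-d$.
\end{proof}

If $p>d/(d-1)$, then $\lambda<0$
and we simply sum~\eqref{eq:Trs} over $j$.
Three cases remain.
In the first two we have $\lambda>0$, and~\eqref{eq:K2} gives
\begin{equation} \label{eq:omega}
  \omega_j \les K^q\,2^{-jq\lambda}.
\end{equation}

\subsection*{The case $p<d/(d-1)$, $q<p'$}

We repeat the known argument~\cite{Bou1985, AHRS},
keeping track of the constant.
The point $(1/p,1/q)$ lies in the interior of the region
where~\eqref{eq:Trs} holds, and on the line
\begin{equation*}
  \frac dr-d+1 = \frac{q\lambda}s,
\end{equation*}
which is neither horizontal nor vertical.
Let $(1/r,1/s)$ be a nearby point of this line.
Use~\eqref{eq:Trs} with the same $s$
and with $1/r\pm\eps$ in place of $1/r$.
Together with~\eqref{eq:omega} this gives,
for the characteristic function of a set $S$,
\begin{equation*}
  \norm{T_j\mathbf{1}_S}_s
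  \les K^{q/s}|S|^{1/r}\min_\pm\,(2^{jd}|S|)^{\pm\eps}.
\end{equation*}
Hence $\sum_{j\ge1}T_j$ has restricted type $(r,s)$
with constant $O(K^{q/s})$.
We take one such point on each side of $(1/p,1/q)$.
As $p<q$, real interpolation~\cite{BerLof1976}
gives the bound $O(K)$ from $L^p$ to $L^q$.

\subsection*{The case $p<d/(d-1)$, $q=p'$}

Put $B_j(r)=\omega_j^{1/r'}2^{j(d/r-d+1)}$.
Its logarithm is affine in $1/r$. Let $1\le j\le k$.
By~\eqref{eq:Trs} and H\"older's inequality,
for $1\le r_1,r_2\le2$ and $1/s=1/r_1'+1/r_2'$,
\begin{equation} \label{eq:square}
  \norm{T_jf\cdot T_kg}_s
  \les B_j(r_1)B_k(r_2)\norm{f}_{r_1}\norm{g}_{r_2}.
\end{equation}
At the corner $(r_1,r_2)=(2,1)$,
lemma~\ref{lem:cone} and~\eqref{eq:TC} improve~\eqref{eq:square}
by the factor $(\omega_k/\omega_j)^{1/2}$.
The point $(1/p,1/p)$ is interior to the square $[1/2,1]^2$.
So it is a convex combination of this corner,
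with a small weight $2\theta\in(0,2/q)$,
and of another point of the square.
Bilinear complex interpolation and~\eqref{eq:omega} give
\begin{align*}
  \norm{T_jf\cdot T_kg}_{q/2}
  &\les 2^{(j+k)\lambda}\,
  \omega_j^{\frac1q-\theta}\omega_k^{\frac1q+\theta}\norm{f}_p\norm{g}_p \\
  &\les K^2\,2^{-q\lambda\theta(k-j)}\norm{f}_p\norm{g}_p.
\end{align*}
Since $T_j=T_j\Pt_j$ and $q>2>p$,
we conclude by lemma~\ref{lem:sum} and~\eqref{eq:LP}.

\subsection*{The case $p=d/(d-1)$}

Now $d\ge3$, $p<q\le d$, and~\eqref{eq:K3} gives
\begin{equation} \label{eq:omegalog}
  \omega_j \les K^q\,j^{-q/d}, \qquad j\ge1.
\end{equation}
This decay is too slow for the previous argument,
so we decompose $f$ according to its size.
Let $\norm{f}_p=1$. Let $f_0$ be the part of $f$ where $|f|<2$ and,
for $m\ge1$, let $f_m$ be the part where $2^m\le|f|<2^{m+1}$.
With $c_m=\norm{f_m}_p$ we have $\sum c_m^p\le1$ and, for $m\ge1$,
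\begin{equation} \label{eq:levels}
  \norm{f_m}_1\le2^{-m(p-1)}, \qquad
  \norm{f_m}_2^{2/d}\norm{f_m}_1^{1-2/d}\approx c_m.
\end{equation}
Since $q>d/(d-1)$, the diagonal case of theorem~\ref{thm:lee}
gives $\norm{Tf_0}_q\les\norm{f_0}_q\les1$.
For $m\ge1$ let $j(m)=\lceil m(p-1)/2\rceil$.
By~\eqref{eq:Trs} with $r=1$ and the bound for $T_0$,
\begin{equation*}
  \sum_{m\ge1}\,\sum_{0\le j<j(m)}\norm{T_jf_m}_q
  \les \sum_{m\ge1}2^{j(m)}2^{-m(p-1)} \les 1.
\end{equation*}
It remains to estimate the sum of the functions
$F_m=\sum_{j\ge j(m)}|T_jf_m|$. Set
\begin{equation*}
  S_m = \Bigl(\sum_{j\ge j(m)}2^{j(d-2)}|T_jf_m|^2\Bigr)^{1/2},
  \qquad H_m = C_{j(m)}f_m,
  \qquad \Omega_m = \omega_{j(m)}.
\end{equation*}
For $j\ge j(m)$ we have
$|T_jf_m|\les\min(2^jH_m,\,2^{-j(d-2)/2}S_m)$.
Summing the two geometric series,
as in Hedberg's inequality~\cite{Hed1972}, we get
\begin{equation} \label{eq:hedberg}
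  F_m \les S_m^{2/d}H_m^{1-2/d}.
\end{equation}
Apply lemmas~\ref{lem:single} and~\ref{lem:cone} to $\Pt_jf_m$
and sum over $j$ by Plancherel's theorem.
For $m,n\ge1$ and $1\le s\le\infty$ we find
\begin{equation} \label{eq:SH}
  \begin{gathered}
    \norm{S_m}_2\les\Omega_m^{1/2}\norm{f_m}_2, \qquad
    \norm{H_m}_s\les\Omega_m^{1/s}\norm{f_m}_1, \\
    \norm{S_mH_n}_2\les\Omega_n^{1/2}\norm{f_m}_2\norm{f_n}_1.
  \end{gathered}
\end{equation}
For $p\le b\le d$ there is $s\in[1,\infty]$ with $1/b=1/d+(1-2/d)/s$.
So H\"older's inequality, \eqref{eq:levels} and~\eqref{eq:omegalog} give
\begin{equation*}
  \norm{F_m}_b \les \Omega_m^{1/b}c_m \les K^{q/b}m^{-q/(bd)}c_m.
\end{equation*}

We group the indices $m$ in dyadic blocks. For $i\ge0$ let
\begin{equation*}
  G_i = \sum_{2^i\le m<2^{i+1}}F_m, \qquad
  \gamma_i = \Bigl(\sum_{2^i\le m<2^{i+1}}c_m^p\Bigr)^{1/p}.
\end{equation*}
Since $p'=d$, the sum of the $c_m$ over the block
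is at most $2^{i/d}\gamma_i$. Hence
\begin{equation} \label{eq:Gb}
  \norm{G_i}_b \les K^{q/b}\,2^{i(1-q/b)/d}\gamma_i,
  \qquad p\le b\le d.
\end{equation}
We claim that, for some $\eps>0$ and all $i\le i'$,
\begin{equation} \label{eq:GG}
  \norm{G_iG_{i'}}_{q/2} \les K^2\,2^{-\eps(i'-i)}\gamma_i\gamma_{i'}.
\end{equation}
If $q<d$, use~\eqref{eq:Gb} with $1/b=1/q-\theta$ for $G_i$
and with $1/b=1/q+\theta$ for $G_{i'}$, where $\theta>0$ is small.
This gives~\eqref{eq:GG} with $\eps=q\theta/d$.

If $q=d$ there is no room to perturb $b$,
and we use the last bound in~\eqref{eq:SH} instead.
By~\eqref{eq:hedberg},
\begin{equation*}
  F_mF_n \les (S_mH_n)^{1/d}\cdot S_m^{1/d}\cdot S_n^{2/d}
  \cdot H_m^{1-2/d}H_n^{1-3/d}.
\end{equation*}
We estimate the four factors in
$L^{2d}$, $L^{2d}$, $L^d$ and $L^\infty$ respectively, and obtain
\begin{equation*}
  \norm{F_mF_n}_{d/2}
  \les \Omega_m^{\frac1{2d}}\Omega_n^{\frac3{2d}}c_mc_n
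  \les K^2\Bigl(\frac mn\Bigr)^{\frac1{2d}}(mn)^{-\frac1d}c_mc_n.
\end{equation*}
As $d/2\ge1$, we may sum over $m$ in the block $i$
and over $n$ in the block $i'$.
This proves~\eqref{eq:GG} with $\eps=1/(2d)$.

Finally, by lemma~\ref{lem:sum} and because $q>p$,
\begin{equation*}
  \Bigl\|\sum_{m\ge1}F_m\Bigr\|_q
  \les K\Bigl(\sum_i\gamma_i^q\Bigr)^{1/q}
  \le K\Bigl(\sum_mc_m^p\Bigr)^{1/p} \le K.
\end{equation*}
The upper bound in theorem~\ref{thm:global} is now proved in all cases.

\section{Examples and an application to the wave equation}
\label{sec:examples}

The lower bound in theorem~\ref{thm:global} follows from three examples,
taken from~\cite{Ste1976, SWW1997, AHRS, RooSee2023}.
The \emph{cap} gives~\eqref{eq:K1},
the \emph{ball} gives~\eqref{eq:K2}
and the \emph{spike} gives~\eqref{eq:K3}.
In each of them finitely many radii are enough,
so discontinuous test functions are allowed.
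We write $x=(x',x_d)\in\R^{d-1}\times\R$.

\begin{example}
  Let $J\subset[1,2]$, $0<\delta\le|J|$, $r\in J$
  and $\rho=(\delta/|J|)^{1/2}$.
  Let $f$ be the characteristic function of the \emph{cap}
  \begin{equation*}
    \bigl\{y: \bigl||y|-r\bigr|\le C\delta,\ |y'|\le3\rho\bigr\},
  \end{equation*}
  which has measure $O(\delta\rho^{d-1})$.
  Suppose that $t\in E\cap J$, $|x'|\le\delta/\rho$
  and $|x_d+t-r|\le\delta$.
  For a unit vector $u$ with $u_d\ge0$ and $|u'|\le\rho$,
  \begin{equation*}
    |x+tu|^2 = (x_d+t)^2+|x'|^2+2t\,x'\cdot u'-2tx_d(1-u_d)
    = r^2+O(\delta).
  \end{equation*}
  Also $|x'+tu'|\le3\rho$, so $x+tu$ lies in the cap if $C$ is large.
  Thus $M_Ef\ges\rho^{d-1}$ on a set of measure
  $\ges N(E\cap J,\delta)\,\delta^d\rho^{1-d}$, and
  \begin{equation*}
    \norm{M_E}_{p\to q} \ges N(E\cap J,\delta)^{\frac1q}\,
    \rho^{(d-1)(\frac1{p'}-\frac1q)}\delta^{\frac dq-\frac1p}.
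  \end{equation*}
\end{example}

\begin{example}
  Let $f$ be the characteristic function of the \emph{ball} $|y|\le2\delta$.
  Then $M_Ef(x)\ges\delta^{d-1}$
  whenever $|x|$ is within $\delta$ of $E$.
  These points form a set of measure $\ges\delta N(E,\delta)$,
  while $\norm{f}_p\approx\delta^{d/p}$.
\end{example}

\begin{example}
  Let $p=d/(d-1)$, let $\delta$ be small,
  and let $f$ be the \emph{spike} which equals $|y|^{1-d}$
  for $\delta\le|y|\le1$ and vanishes elsewhere.
  Then $\norm{f}_p\approx(\log(1/\delta))^{1/p}$.
  If $||x|-t|\le\delta$,
  each dyadic shell between the radii $4\delta$ and $1/2$
  contributes $\ges1$ to $A_tf(x)$.
  Hence $M_Ef\ges\log(1/\delta)$ on the set of the previous example,
  and $1-1/p=1/d$.
\end{example}

\begin{remark}
  The first two examples test level sets of $M_E$
  on characteristic functions.
  Therefore, in the range of theorem~\ref{thm:global}
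  and outside the case~\eqref{eq:K3},
  restricted weak type is equivalent to strong type for every $E$.
\end{remark}

Proposition~\ref{pro:bilinear} also determines
the Sobolev regularity needed to control a wave
over an arbitrary set of times.

\begin{theorem} \label{thm:wave}
  Let $d\ge2$, $2<q<\infty$ and $s<(d+1)/4$.
  For every nonempty $E\subset[1,2]$, the least constant in
  \begin{equation*}
    \Bigl\|\sup_{t\in E}\bigl|e^{it|D|}f\bigr|\Bigr\|_q
    \le C\norm{f}_{H^s}, \qquad f\in\mathcal{S}(\R^d),
  \end{equation*}
  is comparable to
  \begin{equation*}
    K = \sup_{\substack{J\subset[1,2]\\0<\delta\le|J|}}
    N(E\cap J,\delta)^{\frac1q}
    \Bigl(\frac\delta{|J|}\Bigr)^{\sigma(\frac12-\frac1q)}
    \delta^{s-\frac d2+\frac dq}.
  \end{equation*}
\end{theorem}

\begin{proof}
  Linearize the supremum as in section~\ref{sec:dyadic},
  and take $p=2$ and $\nu=d/2-s$.
  Then~\eqref{eq:eta} is the hypothesis on $s$,
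  and~\eqref{eq:cover} is the definition of $K$.
  By~\eqref{eq:majorant}, the $j$-th frequency of the wave
  is $\les W_j(2^{js}\Pt_jf)$.
  Proposition~\ref{pro:bilinear} and lemma~\ref{lem:sum}
  bound the sum over $j\ge1$ in $L^q$ by a constant times
  \begin{equation*}
    K\Bigl(\sum_{j\ge1}2^{jsq}\|\Pt_jf\|_2^q\Bigr)^{1/q}
    \les K\norm{f}_{H^s}.
  \end{equation*}
  For $P_0f$ use the fundamental theorem of calculus in $t$
  and Bernstein's inequality.

  For the converse, let $r$ and $\rho$ be as in the cap example.
  Take $\widehat f=e^{-ir|\xi|}\phi$,
  where $\phi\ge0$ is a bump function adapted to
  \begin{equation*}
    B = \{|\xi'|\le\rho/\delta,\ 1/\delta\le\xi_d\le2/\delta\}.
  \end{equation*}
  If $t\in J$, $|x'|\le\delta/(8\rho)$ and $|x_d+t-r|\le\delta/8$,
  the phase $x\cdot\xi+(t-r)|\xi|$ has modulus less than $1$ on $B$.
  So the maximal function is $\ges|B|\approx\rho^{d-1}\delta^{-d}$
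  on a set of measure $\ges N(E\cap J,\delta)\,\delta^d\rho^{1-d}$,
  while $\norm{f}_{H^s}\approx\delta^{-s}|B|^{1/2}$.
\end{proof}

\begin{remark}
  For $E=[1,2]$ the critical value of $s$
  was found by Rogers and Villarroya~\cite{RogVil2008}.
  It was attained by Cho, Lee and Li~\cite{CLL2025}
  for $q\ne2(d+1)/(d-1)$,
  and by An, Li and Wang~\cite{ALW2026} for the remaining exponent;
  see also~\cite{LeeZha2026}.
  These results show that for $s\ge(d+1)/4$ the set $E$ plays no role:
  the estimate then holds exactly when $s\ge d/2-d/q$.
\end{remark}

\section{Open questions}

\begin{remark}
  In the plane we have not covered the triangle~\eqref{eq:triangle},
  whose vertices are $(1/2,1/2)$, $(1/2,3/10)$ and $(5/12,1/4)$.
  The lower bound and condition~\eqref{eq:eta} remain valid there.
  Only the local estimate is missing:
  theorem~\ref{thm:global} extends to every point of the triangle
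  at which the conclusion of theorem~\ref{thm:local} holds.
\end{remark}

\begin{remark}
  Our arguments need $p<q$.
  On the diagonal one loses nothing
  by adding many translates of the ball example,
  and their maximal functions may overlap in complicated ways.
  The estimate at $Q_{2,\beta}$ for the Cantor set,
  asked for in~\cite{RooSee2025}, is beyond the present method.
\end{remark}

\begin{remark}
  What are the optimal Lorentz spaces
  at the points where $K_{p,q}(E)$ is finite?
  One may also ask for a version of theorem~\ref{thm:global}
  for geodesic spheres on a compact manifold.
\end{remark}

\appendix

\section{Proof of lemma~\ref{lem:sum}}
\label{sec:appendix}

Fix an integer $n\ge\max(q,2)$. Since $q/n\le1$,
\begin{equation*}
  \Bigl(\sum_jF_j\Bigr)^q
  \le \Bigl(\sum_jF_j^{q/n}\Bigr)^n
  \le n!\sum_{j_1\le\dots\le j_n}(F_{j_1}\cdots F_{j_n})^{q/n}.
\end{equation*}
The hypothesis with $j=k$ gives $\norm{F_j}_q\le c_j$.
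We keep the first and the last factor together
and apply H\"older's inequality:
\begin{align*}
  \int(F_{j_1}\cdots F_{j_n})^{q/n}\dd x
  &\le \norm{F_{j_1}F_{j_n}}_{q/2}^{q/n}
  \prod_{1<l<n}\norm{F_{j_l}}_q^{q/n} \\
  &\le 2^{-\eps q(j_n-j_1)/n}\,\frac1n\sum_{l=1}^nc_{j_l}^q.
\end{align*}
Once $l$, $j_l$ and the difference $L=j_n-j_1$ are given,
there are at most $(2L+1)^{n-1}$ choices for the other indices.
The series $\sum_{L\ge0}(2L+1)^{n-1}2^{-\eps qL/n}$ converges,
so the total is $\les\sum_jc_j^q$.

\begin{thebibliography}{99}

\bibitem{ALW2026}
  B.~An, W.~Li and H.~Wang,
  \emph{Endpoint maximal estimates for the half-wave propagator},
  arXiv:2610.27004.

\bibitem{AHRS}
  T.~C. Anderson, K.~Hughes, J.~Roos and A.~Seeger,
  \emph{$L^p\to L^q$ bounds for spherical maximal operators},
  Math. Z. \textbf{297} (2021), 1057--1074.

\bibitem{BRS}
  D.~Beltran, J.~Roos and A.~Seeger,
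  \emph{Spherical maximal operators with fractal sets of dilations
    on radial functions},
  arXiv:2412.09390.

\bibitem{BerLof1976}
  J.~Bergh and J.~L\"ofstr\"om,
  \emph{Interpolation spaces. An introduction},
  Springer-Verlag, Berlin, 1976.

\bibitem{Bou1985}
  J.~Bourgain,
  \emph{Estimations de certaines fonctions maximales},
  C. R. Acad. Sci. Paris S\'er. I Math. \textbf{301} (1985), 499--502.

\bibitem{Bou1986}
  J.~Bourgain,
  \emph{Averages in the plane over convex curves and maximal operators},
  J. Analyse Math. \textbf{47} (1986), 69--85.

\bibitem{CLL2025}
  C.-H. Cho, S.~Lee and W.~Li,
  \emph{Endpoint estimates for maximal operators
    associated to the wave equation},
  arXiv:2501.01686.

\bibitem{Fos2005}
  D.~Foschi,
  \emph{Inhomogeneous Strichartz estimates},
  J. Hyperbolic Differ. Equ. \textbf{2} (2005), 1--24.

\bibitem{Hed1972}
  L.~I. Hedberg,
  \emph{On certain convolution inequalities},
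  Proc. Amer. Math. Soc. \textbf{36} (1972), 505--510.

\bibitem{KeeTao1998}
  M.~Keel and T.~Tao,
  \emph{Endpoint Strichartz estimates},
  Amer. J. Math. \textbf{120} (1998), 955--980.

\bibitem{Ker2001}
  S.~Keraani,
  \emph{On the defect of compactness for the Strichartz estimates
    of the Schr\"odinger equations},
  J. Differential Equations \textbf{175} (2001), 353--392.

\bibitem{Lee2003}
  S.~Lee,
  \emph{Endpoint estimates for the circular maximal function},
  Proc. Amer. Math. Soc. \textbf{131} (2003), 1433--1442.

\bibitem{LRZZ}
  S.~Lee, L.~Roncal, F.~Zhang and S.~Zhao,
  \emph{Endpoint estimates for the fractal circular maximal function
    and related local smoothing},
  arXiv:2506.20390.

\bibitem{LeeZha2026}
  S.~Lee and S.~Zhao,
  \emph{The strong type endpoint estimate
    for the local spherical maximal function},
  arXiv:2610.27803.

\bibitem{RogVil2008}
  K.~M. Rogers and P.~Villarroya,
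  \emph{Sharp estimates for maximal operators
    associated to the wave equation},
  Ark. Mat. \textbf{46} (2008), 143--151.

\bibitem{RooSee2023}
  J.~Roos and A.~Seeger,
  \emph{Spherical maximal functions and fractal dimensions
    of dilation sets},
  Amer. J. Math. \textbf{145} (2023), 1077--1110.

\bibitem{RooSee2025}
  J.~Roos and A.~Seeger,
  \emph{Problems on spherical maximal functions},
  arXiv:2511.11283.

\bibitem{Sch1997}
  W.~Schlag,
  \emph{A generalization of Bourgain's circular maximal theorem},
  J. Amer. Math. Soc. \textbf{10} (1997), 103--122.

\bibitem{SchSog1997}
  W.~Schlag and C.~D. Sogge,
  \emph{Local smoothing estimates related to the circular maximal theorem},
  Math. Res. Lett. \textbf{4} (1997), 1--15.

\bibitem{SWW1995}
  A.~Seeger, S.~Wainger and J.~Wright,
  \emph{Pointwise convergence of spherical means},
  Math. Proc. Cambridge Philos. Soc. \textbf{118} (1995), 115--124.

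\bibitem{SWW1997}
  A.~Seeger, S.~Wainger and J.~Wright,
  \emph{Spherical maximal operators on radial functions},
  Math. Nachr. \textbf{187} (1997), 241--265.

\bibitem{Ste1976}
  E.~M. Stein,
  \emph{Maximal functions. I. Spherical means},
  Proc. Nat. Acad. Sci. U.S.A. \textbf{73} (1976), 2174--2175.

\bibitem{Zha2024}
  S.~Zhao,
  \emph{$L^p$-improving bounds for spherical maximal operators
    over restricted dilation sets: radial improvement},
  arXiv:2412.09882.

\end{thebibliography}

\end{document}
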